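\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\HH{\mathbb H}
\def\TT{\mathbb T}
\def\OO{\mathsf O}
\def\ed{\mathsf e}
\def\one{\mathbf 1}
\def\eps{\varepsilon}
\def\Var{\operatorname{Var}}
\def\dv{\operatorname{div}}
\def\osc{\operatorname{osc}}

\title[On the Tammes Problem for the 3-Sphere]{On the Tammes Problem for the 3-Sphere:\\ Asymptotics and a rigidity property of close packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the densest packings of small congruent balls in the three-dimensional sphere. For balls of diameter $\theta$, we show that the optimal density is $\pi/\sqrt{18}-\theta^{2/3+o(1)}$. This determines the sign and the exponent of the second term in the Tammes problem on $S^3$. In particular, only finitely many numbers of balls can be packed in $S^3$ more densely than the Kepler bound allows in $\RR^3$. The same formula holds for the optimal density in hyperbolic 3-space.

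The densest packings of $\RR^3$ are far from unique, since a crystal can be twinned at no cost in density. We control repeated twinning by a map to a tree, attach a single phase function to a nearly optimal packing, and detect the curvature by comparing this function with its translates.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}
The Tammes problem asks for $N$ points on a sphere whose minimal distance is as large as possible. On $S^2$, a bound of L.~Fejes T\'oth \cite{FT} shows that $N\geq3$ congruent caps always pack less densely than the hexagonal packing of the plane. Habicht and van der Waerden \cite{HW} proved that the optimal density converges to the planar one, and began the study of the rate of convergence. In every dimension the limit is the Euclidean packing density; see Hamkins and Zeger \cite{HZ} for asymptotically optimal codes. By the theorem of Hales and Ferguson \cite{H1,HF}, the limit on $S^3$ is $\pi/\sqrt{18}=0.740\ldots$.

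On $S^3$, however, curvature can help. Five regular tetrahedra around an edge of $\RR^3$ leave a gap, which positive curvature closes, and the vertices of the 600-cell give a packing of density $0.774\ldots$. For this reason packings of $S^3$ are a standard model of geometric frustration \cite{Ma,SM}. The simplex bound of B\"or\"oczky \cite{Bo} tends to $0.779\ldots$ for small balls, so it gives no information on the second term. To our knowledge, even the sign of this term has not been determined, either on $S^3$ or for the optimal density in $\HH^3$ defined by Bowen and Radin \cite{BR}.

In this paper we determine the sign and the exponent in both spaces. The main step is a rigidity property of nearly optimal packings. Stability of optimal packings in dimensions 8 and 24 was studied in \cite{BRR}, and polycrystals of sticky disks in the plane in \cite{FKS}. In those settings the optimal periodic structure is a single lattice. In dimension three there are uncountably many optimal stackings, and repeated twinning produces infinitely many crystal orientations. Moreover, a packing with dislocations is not a deformation of a reference crystal, so the geometric rigidity estimate of \cite{FJM} does not apply to it directly.

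\subsection{Main results}
Let $N(\theta)$ be the largest number of points of the unit sphere $S^3$ with mutual angular distances at least $\theta$. Let $\Delta_+(\theta)$ be the density of the corresponding packing by balls of diameter $\theta$, and let $\theta_N$ be the largest minimal distance of $N$ points.

\begin{theorem}\label{thmS}
There is a constant $C$ such that, for every $\eps>0$ and all sufficiently small $\theta$,
\begin{equation}\label{main}
\theta^{2/3+\eps}\ \le\ \frac{\pi}{\sqrt{18}}-\Delta_+(\theta)\ \le\ C\,\theta^{2/3}.
\end{equation}
In particular,
\[
N(\theta)=2\sqrt2\,\pi^2\,\theta^{-3}-\theta^{-7/3+o(1)}
\quad\text{and}\quad
\theta_N=\Big(\frac{2\sqrt2\,\pi^2}{N}\Big)^{1/3}-N^{-5/9+o(1)}.
\]
\end{theorem}

Following \cite{BR}, let $\Delta_-(\theta)$ be the supremum, over all isometry-invariant random packings of $\HH^3$ by balls of diameter $\theta$, of the probability that a given point is covered.

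\begin{theorem}\label{thmH}
The inequalities \eqref{main} also hold for $\Delta_-(\theta)$.
\end{theorem}

The left inequality in \eqref{main} comes from a local statement. Rescale so that the balls have diameter $\sqrt2$ and the space $X$ has curvature $\pm R^{-2}$. In Definition \ref{defm} we attach to a packing an \emph{excess function} $m:X\to[0,1]$. It equals $1$ where the packing is not nearly close-packed, and elsewhere it measures the gaps between neighbouring balls. Twin boundaries and stacking faults do not contribute to it.

\begin{theorem}\label{thmR}
Let $\eps>0$ and $\ell=R^{2/3}$. If $R$ is sufficiently large, then for every packing of $X$ and every ball $B$ of radius $2\ell$,
\[
\int_B m\ \geq\ \ell^{\,2-\eps}.
\]
\end{theorem}

\begin{remark}
We do not know whether $\theta^{2/3+\eps}$ can be replaced by $c\,\theta^{2/3}$ in \eqref{main}. The loss occurs only in Section \ref{secorient}, where twins nested inside twins are controlled. Our proof uses compactness and gives no explicit threshold for $\theta$.
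\end{remark}

\subsection{Outline of the paper}
In Section \ref{secprelim} we review close packings, the group generated by twinning, the Hales--Ferguson inequality and some facts from compensated compactness. In Section \ref{secrigid} we first bound the mean excess by the loss of density (Proposition \ref{stability}). We then show that a packing of small excess uses boundedly many generations of twins outside a small set (Propositions \ref{tame} and \ref{depth}). This defines a phase function, from which we deduce Theorem \ref{thmR}. Finally, Theorems \ref{thmS} and \ref{thmH} are proved in Section \ref{secasym}.

\section{Preliminary}\label{secprelim}

Throughout, $X$ is the 3-sphere or the hyperbolic 3-space of curvature $\pm R^{-2}$, with $R$ large. A \emph{packing} of $X$ or of $\RR^3$ is a set $V$ whose points have mutual distances at least $\sqrt2$. It is \emph{saturated} if it is maximal. The letters $C,c$ denote positive constants, which are absolute unless stated otherwise. We write $kB$ for the concentric dilate of a ball $B$.

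\subsection{Close packings and the excess function}
The face-centered cubic lattice is $\Lambda=\{x\in\ZZ^3: x_1+x_2+x_3\text{ even}\}$. A \emph{Barlow packing} is a stack of triangular layers of edge length $\sqrt2$, each resting in the hollows of the previous one. The twelve neighbours of a point form a cuboctahedron or an anticuboctahedron, which we call the two \emph{patterns}. Each Voronoi cell has volume $2$, and its centroid is the corresponding point of the packing. See \cite[Chapter 1]{H2}.

Fix a small absolute constant $\delta_0>0$.

\begin{definition}\label{defm}
Let $V$ be a packing of $X$.
\begin{enumerate}
\item A \emph{bond} is a segment of length at most $1.7$ joining two points of $V$.
\item A point $v\in V$ is \emph{regular} if it has exactly twelve bonds, and their other ends are within $\delta_0$ of a pattern in normal coordinates at $v$.
\item A point $x\in X$ is \emph{good} if $V\cap B(x,20)$ is nonempty and consists of regular points.
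\item If $x$ is not good, then $m(x)=1$. If $x$ is good, then $m(x)$ is the largest value of $|b|-\sqrt2$ over the bonds $b\subset B(x,10)$.
\end{enumerate}
\end{definition}

A good point is within distance $2$ of $V$, since otherwise a neighbour of the nearest point of $V$ would be nearer. Considering a unit ball around an irregular point, around a bond, or inside a hole, we get
\begin{equation}\label{spread}
m(x)\le C\int_{B(x,30)}m .
\end{equation}

Near a good point, the bonds are the edges of a tiling by nearly regular tetrahedra and octahedra, called \emph{cells}, with eight tetrahedra and six octahedra at each vertex. Indeed, the triangular faces of the pattern at $v$ span tetrahedra with $v$. In either pattern, two points that subtend a right angle are opposite vertices of a square face. Applying this at the vertices of a square face of the pattern at $v$ completes that face to an octahedron. A \emph{twin face} is a face between two cells of the same kind. There is none at a cuboctahedral vertex. At an anticuboctahedral vertex, the twin faces are the six triangles of the equatorial plane.

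In a coordinate chart we replace each cell by the Euclidean convex hull of its vertices, and cut each octahedron into eight simplices at the barycenter of its vertices. A map is \emph{piecewise linear} if it is affine on these simplices and on the tetrahedra.

\begin{lemma}\label{develop}
Let $\rho\geq1$ and $\rho^2\tau\le c$. Suppose that $m\le\tau$ on a ball $B(x,100\rho)$ of a $(1+\tau)$-bi-Lipschitz chart. Then a piecewise linear map takes the cells meeting $B(x,10\rho)$ to cells of a Barlow packing. It moves points by at most $C\rho^2\tau$, and its derivative is within $C\rho\tau$ of the identity.
\end{lemma}

\begin{proof}
Both polyhedra are infinitesimally rigid, so each cell is within $C\tau$ of a regular one. Map the cell at $x$ onto a nearby regular cell. Continue across faces, each time onto the regular cell on the other side of the image face. This closes up around every vertex, because both patterns are realized by regular cells, so it defines a map on the ball. The derivative changes by at most $C\tau$ at each step. This gives the estimates and injectivity.

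In the image, the twin faces form planes that run across the whole ball. They are disjoint there, since a vertex lies on at most one of them. Each region between them is a piece of a copy of $\Lambda$, so two planes bounding it are parallel or make the angle $\arccos(1/3)$. Two planes that make this angle and meet $B(x,15\rho)$ intersect in $B(x,30\rho)$. Hence all the twin planes meeting $B(x,15\rho)$ are parallel.
\end{proof}

\subsection{The twinning group and its tree}
Let $\OO$ be the group of signed permutation matrices. Let $n_1,\dots,n_4$ be the vectors $(1,\pm1,\pm1)$, and let $s_i=I-\frac23n_in_i^{\top}$. The group $\OO$ permutes the reflections $s_i$ by conjugation. Let $G$ be generated by $\OO$ and the $s_i$. The next lemma is the classical fact that a chain of regular tetrahedra cannot close \cite{S}.

\begin{lemma}\label{tree}
The graph with vertex set $G/\OO$, in which $g\OO$ is joined to each $gs_i\OO$, is a $4$-regular tree.
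\end{lemma}

\begin{proof}
We have $3s_i\equiv n_in_i^\top \pmod 3$, and $n_i\cdot n_j=\pm1$ for $i\ne j$. So a reduced word $w$ of length $k\geq1$ in the $s_i$ satisfies $3^kw\not\equiv0\pmod3$, and is not in $\OO$.
\end{proof}

Let $|g|$ be the distance from $\OO$ to $g\OO$ in the tree. Then $3^{|g|}g$ is an integer matrix. To the edge $\ed$ joining $g\OO$ and $gs_i\OO$ we attach the plane $\Pi_\ed=(gn_i)^\perp$. The planes of adjacent edges make the angle $\arccos(1/3)>70^\circ$.

A \emph{frame} of a cell is the derivative of a piecewise linear map onto a translate of $gT$, where $T$ is a cell of $\Lambda$ and $g\in G$. Its \emph{type} is the vertex $g\OO$. Choose one frame of type $\OO$ for each cell, and let $F(x)$ be its value at $x$. Every frame of the cell is then $gF$ for a unique $g\in G$. A frame continues across a face as in Lemma \ref{develop}. The type is unchanged unless the face is a twin face. In that case the type moves along an edge $\ed$, and both frames map the plane of the face onto $\Pi_\ed$.

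\begin{definition}
Let $U$ be an open set of good points. A \emph{lift} on $U$ is a function $A=gF$, where $g:U\to G$ is locally constant inside the cells and, across each face, one frame continues the other.
\end{definition}

For matrices $P,Q$ we write $P\sim_{k,\delta}Q$ if $\|P-gQ\|\le\delta$ for some $g\in G$ with $|g|\le k$. The relation is symmetric, and both indices add under composition. In a Barlow packing the types are the two ends of one edge. Thus, in the setting of Lemma \ref{develop},
\begin{equation}\label{base}
F(y)\sim_{1,C\rho\tau}F(y')\qquad\text{for all }y,y'\in B(x,10\rho).
\end{equation}

\subsection{The Hales--Ferguson inequality}
We use the Kepler conjecture in the local form in which it was proved. Let $\Omega(v)$ be the Voronoi cell of $v$.

\begin{theorem}[\cite{H1,HF}]\label{kepler}
There is a rule that assigns to each saturated packing $V\subset\RR^3$ numbers $a(v,u)=-a(u,v)$, for $u,v\in V$, with the following properties.
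\begin{enumerate}
\item We have $|a(v,u)|\le C$, and $a(v,u)=0$ if $|u-v|>C$. The rule is invariant under isometries, and $a(v,u)$ is determined by $V\cap B(v,C)$.
\item The number $E(v)=|\Omega(v)|-2+\sum_ua(v,u)$ is nonnegative.
\item For each $\delta>0$ there is $c(\delta)>0$ such that, if $E(v)<c(\delta)$, then exactly twelve other points of $V$ lie within $1.75$ of $v$, and they are within $\delta$ of a pattern centered at $v$.
\end{enumerate}
\end{theorem}

\begin{remark}
In \cite{H1,HF} the balls have diameter $2$, and the correction to $|\Omega(v)|$ has two parts. The first replaces the Voronoi cells by the $V$-cells $\Omega'(v)$, which also tile space and stay within bounded distance of $v$. The second consists of terms $\alpha(S,v)$, attached to the simplices $S$ of the $Q$-system, whose sum over the four vertices of $S$ is zero. One obtains (1) by putting
\[
a(v,u)=|\Omega'(v)\cap\Omega(u)|-|\Omega'(u)\cap\Omega(v)|+\tfrac14\sum_{S\ni u,v}\big(\alpha(S,v)-\alpha(S,u)\big);
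\]
see also \cite{L}. Statement (2) is \cite[Theorem 1.6]{H1}. The score is a continuous function on the compact space of decomposition stars. By \cite[Theorem 1.7]{H1}, at a maximum the neighbours within distance $2.51$ (in our scale $1.77\ldots$) form a pattern. This gives (3). See \cite{H+} for revisions to the proof.
\end{remark}

Define
\[
J(v)=\tfrac12\sum_ua(v,u)(v-u)-\int_{\Omega(v)}(y-v)\,dy .
\]
This vector is bounded, is determined by $V\cap B(v,C)$, and is equivariant under isometries. By Taylor's formula and the antisymmetry of $a$, every compactly supported $C^2$ function $\chi$ satisfies
\begin{equation}\label{weighted}
\sum_v\chi(v)E(v)=\int\chi-2\sum_v\chi(v)+\sum_v\nabla\chi(v)\cdot J(v)+O\Big(\sum_v\sup_{B(v,C)}|\nabla^2\chi|\Big).
\end{equation}

\subsection{Compensated compactness}
The first lemma is a quantitative form of a lemma of Murat \cite{Mu}.

\begin{lemma}\label{murat}
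On a fixed ball, let $T=\dv Y+q$ with $Y$ and $q$ bounded. If $T$ is a measure of total variation at most $\sigma$, then $\|T\|_{H^{-1}}\le C\sigma^{1/2}$, where $C$ depends on the ball and the bounds.
\end{lemma}

\begin{proof}
Let $\phi$ be a real test function with $\|\phi\|_{H^1}=1$. Its truncation at the levels $\pm h$ contributes at most $h\sigma$ to $\langle T,\phi\rangle$. The remainder is supported on a set of measure at most $h^{-2}$, so it contributes at most $C/h$. Take $h=\sigma^{-1/2}$.
\end{proof}

\begin{theorem}[Tartar \cite{T}]\label{tartar}
Let $\xi$ range over a finite subset of $\RR^3$. Suppose that $f_{\xi,n}\rightharpoonup0$ in $L^2$ and $\xi\cdot\nabla f_{\xi,n}\to0$ in $H^{-1}$. Let $Q$ be a Hermitian form that is nonnegative on every vector $(z_\xi)$ supported on the $\xi$ in one plane through the origin. Then every distributional limit of $Q((f_{\xi,n})_\xi)$ is nonnegative.
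\end{theorem}

The next lemma says that two transverse laminates must overlap. Statements of this kind are familiar in the theory of twinning; compare \cite{BJ,DM}.

\begin{lemma}\label{laminate}
Let $f,f':B(0,10)\to[0,1]$ satisfy $ff'=0$, and let $\Pi,\Pi'$ be planes making an angle of at least $60^\circ$. Suppose that $\partial_tf$ and $\partial_{t'}f'$ have $H^{-1}$ norm at most $\sigma^{1/2}\le1$ for all unit vectors $t\in\Pi$ and $t'\in\Pi'$. Then
\[
\int_{B(0,1)}f\cdot\int_{B(0,1)}f'\le C\sigma^{1/12}.
\]
\end{lemma}

\begin{proof}
Let $\psi$ be a cutoff equal to $1$ on $B(0,6)$, and put $g=\psi f$ and $g'=\psi f'$. For $k\geq1$ and a unit vector $t\in\Pi$, the function $|\zeta\cdot t|\,|\zeta|^{-1}\hat g(\zeta)$ has norm at most $C(\sigma^{1/2}+1/k)$ in $L^2(|\zeta|>k)$. The same holds for $g'$ and $\Pi'$. Since these planes span $\RR^3$,
\[
\int_{|\zeta|>k}|\hat g||\hat g'|\le C(\sigma^{1/2}+1/k).
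\]
Put $\rho=\sigma^{1/6}$ and $k=\sigma^{-1/12}$. As $\int gg'=0$, Plancherel's formula gives, for $|h|\le2\rho$,
\[
\int g(x+h)g'(x)\,dx\le C(k\rho+\sigma^{1/2}+1/k)\le C\sigma^{1/12}.
\]
So the mollifications at scale $\rho$ satisfy $\int_{B(0,5)}f_\rho f'_\rho\le C\sigma^{1/12}$. Also $|\partial_tf_\rho|\le C\sigma^{1/2}\rho^{-5/2}=C\sigma^{1/12}$, and likewise for $f'_\rho$. Take a parallelepiped between $B(0,2)$ and $B(0,5)$ with faces parallel to $\Pi$ and $\Pi'$. On it, $f_\rho$ and $f'_\rho$ are within $C\sigma^{1/12}$ of functions of two different coordinates. The result follows from Fubini's theorem.
\end{proof}

\section{Nearly optimal packings and their rigidity}\label{secrigid}

\subsection{Stability of the Kepler bound in curved space}
In a chart of radius $L$, the distortion is of order $L^2/R^2$, and the term with $J$ in \eqref{weighted} has relative size $1/L$. The sum of these errors is at least of order $R^{-2/3}$, which is too large for our purpose. We therefore show first that $J$ averages out in a close packing. Fix a smooth $\beta\geq0$, supported in the unit ball, with $\int\beta=1$.

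\begin{lemma}\label{flux}
Let $V\subset\RR^3$ be a saturated packing and $p\geq1$. Suppose that, in $B(x,10p)$, $V$ is obtained from a Barlow packing $V_0$ by moving each point by at most $p^{-3}$. Then
\[
\Big|\sum_v\beta\Big(\frac{v-x}{p}\Big)J(v)\Big|\le Cp^{5/2}.
\]
\end{lemma}

\begin{proof}
We may assume that $x=0$ and that $p$ is large. Let $n$ be the unit normal of the layers of $V_0$, or the direction of a bond within a layer. Three such vectors form a basis of fixed shape, so it suffices to bound the $n$-component. Use coordinates $(y,z)$ with $y$ along $n$.

Consider the planes $y=y_0$ that contain points of $V_0$. They are equally spaced, at distance $2/\sqrt3$ or $1/\sqrt2$. For each of them, the part of $V_0$ in $y\le y_0$ together with its mirror image is again a Barlow packing.

Put $t=p^{1/2}$. Let $h$ be a smooth nondecreasing function that rises from $0$ to $1$ on $[-t,t]$, with $|h''|\le Ct^{-2}$. Fix $|s|\le p$, put $b(z)=\beta((s,z)/p)$, and choose a plane as above with $s+2t\le y_0\le s+3t$. We build a test packing in $B(0,5p)$. Keep the points of $V$ that come from $y<y_0$, translated by $-Cp^{-3}n$. Add their mirror images and the points of $V_0$ in the plane. The translation ensures that all distances are at least $\sqrt2$. Then saturate; this adds no point in $B(0,4p)$.

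Apply \eqref{weighted} to the test packing, with $\chi=b(z)h(y-s)$ for $y\le y_0$, extended by reflection. The support of $\chi$ has volume $O(p^{5/2})$, and $|\nabla_z\chi|+|\nabla^2\chi|\le C/p$. So the error term and the terms with $\nabla_z\chi$ are $O(p^{3/2})$. So is $\int\chi-2\sum\chi(v)$, because the Voronoi cells of a Barlow packing have volume $2$ and are centered at its points. Where $h'(y-s)\ne0$, the vectors $J$ are those of $V$, and the mirror image contributes the same amount. Since $E\geq0$, we obtain
\[
\sum_{v=(y,z)\in V}b(z)\,h'(y-s)\,J(v)\cdot n\ \geq\ -Cp^{3/2}.
\]
Placing the mirror on the other side of the slab $|y-s|\le t$ gives the opposite bound. Finally, integrate over $|s|\le p$, and use
\[
\int\beta((s,z)/p)\,h'(y-s)\,ds=\beta((y,z)/p)+O(t/p).\qedhere
\]
\end{proof}

An \emph{invariant packing} is a random packing of $X$ whose law is invariant under isometries. We write its expected number of points per unit volume as $(1-\mathfrak d)/2$, and call $\mathfrak d$ the \emph{deficit}. Let $\overline m$ be the expectation of $m(x)$, which does not depend on $x$.

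\begin{proposition}\label{stability}
Every invariant packing satisfies
\[
\overline m\le C\big(\max(\mathfrak d,0)+R^{-2/3-1/60}\big).
\]
\end{proposition}

\begin{proof}
Write $\mathfrak d_+=\max(\mathfrak d,0)$, and let $q$ be the probability that a given point is not good. Near the regular shape, the volume of a tetrahedron or an octahedron is a smooth function of its edge lengths. At that shape the partial derivatives are equal by symmetry and positive by homogeneity. Give each good $v\in V$ a quarter of the volume of each tetrahedron at $v$ and a sixth of the volume of each octahedron at $v$. Its share is at least
\[
2+c\sum_{b\ni v}(|b|-\sqrt2)-CR^{-2}.
\]
The shares add up to at most $1$ per unit volume; in $\HH^3$ this is the mass transport principle. The points of $V$ that are not good have intensity at most $Cq$. Therefore
\begin{equation}\label{strain}
\overline m\le C(\mathfrak d_++q+R^{-2}).
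\end{equation}

To bound $q$, put $L=R^{2/3-1/120}$ and $p=R^{1/20}$. Take normal coordinates on a ball of radius $L$, dilated by $1+CL^2/R^2$ so that $V$ becomes a Euclidean packing. Extend it to a saturated packing $V'$. Let $\chi\geq0$ be a cutoff at scale $L$, equal to $1$ on $B(0,L/4)$ and supported in $B(0,L/2)$. By Theorem \ref{kepler}(3), a point of $B(0,L/5)$ that is not good lies within distance $21$ of a point of $V'\setminus V$ or of a point with $E\geq c$. Hence \eqref{weighted} bounds the volume of such points by a constant times
\begin{equation}\label{bound}
\int\chi-2\sum_{v\in V}\chi(v)+\sum_{v\in V'}\nabla\chi(v)\cdot J(v)+CL .
\end{equation}
The expectation of the first two terms together is $(\mathfrak d+O(L^2/R^2))\int\chi$. The third term is
\[
\int\nabla\chi(x)\cdot p^{-3}\sum_{v\in V'}\beta\Big(\frac{v-x}p\Big)J(v)\,dx+O(pL).
\]
If $m\le p^{-6}$ on $B(x,100p)$, then Lemmas \ref{develop} and \ref{flux} bound the integrand by $Cp^{-1/2}/L$. By \eqref{spread}, the remaining points $x$ have volume at most $Cp^9\int_{B(0,L)}m$, and there the integrand is at most $C/L$. Taking expectations in \eqref{bound}, we get
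\[
q\le C\Big(\mathfrak d_++\frac{L^2}{R^2}+\frac{p^{-1/2}}{L}+\frac p{L^2}+\frac{p^9}{L}\,\overline m\Big).
\]
The three middle terms are at most $R^{-2/3-1/60}$, and $p^9/L\to0$. Together with \eqref{strain}, this proves the proposition.
\end{proof}

\subsection{Orientation of the cells}\label{secorient}
We now begin the proof of Theorem \ref{thmR}, by contradiction. Recall that $\ell^3=R^2$. We use a conformal chart in which the metric is $\lambda^2|dx|^2$, with
\begin{equation}\label{metric}
\lambda(x)^2=\Big(1\pm\frac{|x|^2}{4R^2}\Big)^{-2}=1\mp\frac{|x|^2}{2\ell^3}+O(\ell^{-2})\qquad(|x|\le\ell).
\end{equation}
Here $|\lambda-1|\le\ell^{-1}$ and $|\nabla\lambda|\le\ell^{-2}$. Put $\mu=(m+\ell^{-2})\,dx$. If Theorem \ref{thmR} fails, then there are $\eps\in(0,1/4)$ and a sequence of packings with $R\to\infty$ and
\begin{equation}\label{assume}
\mu(B(0,\ell))\le\ell^{\,2-3\eps}.
\end{equation}
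We assume this for the rest of Section \ref{secrigid}. By the infinitesimal rigidity of the cells, any lift $A$ satisfies
\begin{equation}\label{liftbound}
\|A^\top A-\lambda^2I\|\le C(m+\ell^{-2}),
\end{equation}
and its jumps across the faces of the simplices obey the same bound.

We use three parameters: a large power of two $M$, depending on $\eps$; then a small $\delta$, depending on $M$; and then a small $\eta\le\delta$. The constants in Lemmas \ref{lifting} and \ref{concentration} do not depend on them.

\begin{definition}
Let $B$ be a ball whose radius $s\geq1$ is a power of two, with $200B\subset B(0,\ell)$.
\begin{enumerate}
\item $B$ is \emph{light} if $\mu(200B)\le\eta\,s^{2-\eps}$.
\item $B$ is \emph{tame} if there is a matrix $F_B$ such that, on at least $99\%$ of $B$, the point $x$ is good and $F(x)\sim_{1,\delta}F_B$.
\end{enumerate}
\end{definition}

By \eqref{spread} and \eqref{base}, we can choose $\eta$ so that, for large $R$, every light ball of radius at most $M$ is tame, with the relation holding at every one of its points.

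\begin{lemma}\label{lifting}
Let $B$ be a ball as above, of radius $s\geq M$, and suppose that all light balls of radius at most $s/M$ are tame. Put
\[
\sigma=\eta^{-1}(s/M)^{\eps}\,s^{-2}\mu(200B).
\]
If $\sigma\le c$, then there is a lift $A$ on an open set $U\subset10B$ with
\[
|10B\setminus U|\le C\sigma s^3,\qquad \operatorname{Per}(U;10B)\le C\sigma s^2,\qquad |DA|(U)\le C\eta\sigma s^2 .
\]
\end{lemma}

\begin{proof}
Consider the balls $B(x,200t)$, where $x\in10B$, $t\le s/M$, and $B(x,t)$ is not light. By the Vitali lemma, they are covered by finitely many closed balls of radii $1000t_i$ with $\sum t_i^{2-\eps}\le\eta^{-1}\mu(200B)$. Thus $\sum t_i^2\le\sigma s^2$. Remove these balls from $10B$, and let $U$ be the component of largest volume. The perimeter bound is clear, and the volume bound follows from the relative isoperimetric inequality. For $x\in U$, all the balls $B(x,t)$ with $t=1,2,4,\dots,s/M$ are light, hence tame.

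Call tame balls and good points \emph{nodes}, so that each node $\alpha$ carries a nearly orthogonal matrix $F_\alpha$. Two nodes are \emph{linked} if $\|F_\alpha-g_{\alpha\alpha'}F_{\alpha'}\|\le2\delta$ for some $g_{\alpha\alpha'}\in G$ with $|g_{\alpha\alpha'}|\le2$. Around a closed chain of $k$ links, the product of these elements is within $Ck\delta$ of $I$ and has entries in $3^{-2k}\ZZ$. We choose $\delta$ so small that this product equals $I$ whenever $k\le CM^3$. In particular, $g_{\alpha\alpha'}$ is unique.

Tame balls $B(x,t)$ and $B(x,t/2)$ are linked, because some point is exceptional for neither. The same holds for tame balls $B(x,t)$ and $B(x',t)$ with $|x-x'|\le t/2$. For $x\in U$, the ball $B(x,1)$ is linked to $x$.

Put $t=s/M$, and take a maximal $(t/10)$-separated subset of $U$. Join two of its points when their distance is at most $t/2$. This graph is connected and has at most $CM^3$ vertices, so the product around each of its cycles is trivial. Hence there are $g_y\in G$ with $g_{y'}=g_y\,g_{B(y,t),B(y',t)}$ along its edges. For $x\in U$, choose a vertex $y$ within $t/10$ of $x$. Let $g(x)$ be $g_y$ times the product along the chain
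\[
B(y,t),\ B(x,t),\ B(x,t/2),\ \dots,\ B(x,1),\ x .
\]
If $x'$ is close to $x$, their two chains are the sides of a ladder of links, and every square of the ladder has trivial product. So $g(x)$ does not depend on $y$, and $g(x')=g(x)g_{xx'}$. By uniqueness, $g_{xx'}F(x')$ is the continuation of the frame $F(x)$. Thus $A=gF$ is a lift. Its jumps have total mass at most $C\mu(200B)\le C\eta\sigma s^2$.
\end{proof}

\begin{lemma}\label{concentration}
In the setting of Lemma \ref{lifting}, there is a matrix $F_B$ such that, for every $\delta'>0$, the relation $F(x)\sim_{1,\delta'}F_B$ holds on $B\cap U$ outside a set of volume at most $C(\sigma^{1/12}+\eta\sigma/\delta')|B|$.
\end{lemma}

\begin{proof}
Rescale $B$ to the unit ball. Let $\overline A$ be the entrywise median of $A\one_U$ on $10B$. The Poincar\'e inequality in $BV$ gives $\int_{10B}\|A\one_U-\overline A\|\le C\sigma$. In particular, $\overline A$ is nearly orthogonal. Apply the same inequality to the functions $\one_U\min(1,3(A_{ij}-\overline A_{ij})_\pm/\delta')$, which vanish on half of $10B$. This shows that $\|A-\overline A\|\le\delta'$ outside a set of volume $C(\sigma+\eta\sigma/\delta')$.

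Let $S$ be one of the two half-trees cut off by an edge $\ed$, and let $f_S$ be the indicator function of the points of $U$ whose type lies in $S$. Inside $U$, it jumps only across faces that $A$ maps onto $\Pi_\ed$. For a unit vector $t\in\Pi_\ed$, the field $A^{-1}t$ is tangent to those faces. Hence $\dv(f_SA^{-1}t)$ has total variation at most $C\sigma$ in $10B$. By Lemma \ref{murat} and the bound on $A-\overline A$, the derivative of $f_S$ along $\overline A{}^{-1}t$ has $H^{-1}$ norm at most $C\sigma^{1/2}$. If $S$ and $S'$ are disjoint half-trees cut off by adjacent edges, Lemma \ref{laminate} therefore gives
\begin{equation}\label{product}
\int_Bf_S\cdot\int_Bf_{S'}\le C\sigma^{1/12}.
\end{equation}

Choose a vertex $g_0\OO$ such that each of the four branches at it carries at most half of the volume of $B\cap U$. The vertices at distance at least $2$ from $g_0\OO$ form twelve half-trees $S'$. Each lies in one branch, and the complement $S$ of that branch carries at least half of the volume. By \eqref{product}, the type is within distance $1$ of $g_0\OO$ outside a set of volume $C\sigma^{1/12}$. Take $F_B=g_0^{-1}\overline A$.
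\end{proof}

\begin{proposition}\label{tame}
If $M$ is large enough, then every light ball is tame.
\end{proposition}

\begin{proof}
We use induction on the radius $s$, the case $s\le M$ being known. A light ball has $\sigma\le M^{-\eps}$. By Lemmas \ref{lifting} and \ref{concentration} with $\delta'=\delta$, its exceptional fraction is at most $CM^{-\eps/12}$. This is less than $1/100$ for large $M$.
\end{proof}

From now on $M,\delta,\eta$ are fixed, and constants may depend on $\eps$. Let $s_*$ be a power of two between $\ell/1000$ and $\ell/500$, and put $B_*=B(0,s_*/2)$.

\begin{proposition}\label{depth}
After a rotation or reflection of the chart, there are an integer $K=K(\eps)$ and a lift $A=gF$ on an open set $U\subset B_*$ such that
\[
|g|\le K,\qquad \sup_U\|A-I\|\to0,\qquad |B_*\setminus U|=o(\ell^3),\qquad \operatorname{Per}(U;B_*)=o(\ell^2).
\]
\end{proposition}

\begin{proof}
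Call $x\in B_*$ \emph{quiet} if $\mu(B(x,200s))\le\ell^{-2\eps}s^2$ for $s=1,2,4,\dots,s_*$. By \eqref{assume} and the Vitali lemma, the other points are covered by finitely many closed balls whose squared radii add up to at most $C\ell^{2-\eps}$. Let $U$ be the complement of these balls in $B_*$.

Let $x\in U$. For $M\le s\le s_*$, the ball $B(x,s)$ has $\sigma\le C\ell^{-\eps}$, and so does $B(0,s_*)$. By Proposition \ref{tame}, Lemma \ref{concentration} applies to these balls. With $\delta'=\ell^{-\eps/2}$, their exceptional fractions are at most $C\ell^{-\eps/12}$. If the radii of two of the concentric balls have ratio at most $\ell^{\eps/40}$, then some point is exceptional for neither, since $3/40<1/12$. The same is true of $B(x,s_*)$ and $B(0,s_*)$. In both cases the matrices given by the lemma are related by $\sim_{2,2\delta'}$.

At most $50/\eps$ such steps lead from the radius $s_*$ to the radius $M$, where \eqref{base} applies with $\tau=O(\ell^{-2\eps})$. Therefore $F(x)\sim_{K,o(1)}F_{B(0,s_*)}$, uniformly on $U$. The matrix $F_{B(0,s_*)}$ is within $o(1)$ of an orthogonal matrix, which we may take to be $I$. So there is a unique $g(x)$ with $|g(x)|\le K$ and $g(x)F(x)=I+o(1)$. The elements with $|g|\le K+1$ form a finite set, so these frames continue one another across faces.
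\end{proof}

\subsection{The phase function and its properties}
The lift of Proposition \ref{depth} maps the edges of every simplex into $g\ZZ^3\subset3^{-K}\ZZ^3$. It is therefore the derivative of a continuous map
\[
u:U\to\TT=\RR^3/3^{-K}\ZZ^3,
\]
whose affine pieces vanish at the vertices of the simplices. We call $u$ the \emph{phase function}, and extend it by $0$ outside $U$. By \eqref{assume} and \eqref{liftbound}, the measure
\[
\nu=|D\one_U|+|D(A\one_U)|+\|AA^\top-\lambda^2I\|\one_U\,dx
\]
has mass $o(\ell^2)$ on $B_*$.

The map $u$ need not lift to $\RR^3$, because dislocations may run through the complement of $U$. We shall instead study the difference between $u$ and a translate of $u$. By a classical device in the rigidity theory of surfaces \cite{P}, the difference of two maps inducing the same metric satisfies a linear equation. The following lemma treats that equation for maps into a torus.

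\begin{lemma}\label{torus}
There is $\delta_2>0$ with the following property. Let $v_n:B(0,5)\to\TT$ be measurable maps that generate the Young measure $(\gamma_x)$. Suppose that
\begin{enumerate}
\item $\xi\cdot\nabla e^{i\xi\cdot v_n}\to0$ in $H^{-1}$ for every character $e^{i\xi\cdot w}$ of $\TT$; and
\item for $x$ in a set of positive measure, $\gamma_x$ gives mass at least $1/2$ to some ball of radius $\delta_2$.
\end{enumerate}
Then $v_n$ converges in measure to $x\mapsto a+Sx$, with $S$ skew-symmetric.
\end{lemma}

\begin{proof}
Rescale the target so that $\xi$ ranges over $\ZZ^3$. The weak limit $z_\xi(x)=\int e^{i\xi\cdot w}d\gamma_x(w)$ satisfies $\xi\cdot\nabla z_\xi=0$.

\emph{Step 1: at almost every point as in (2), $\gamma_x$ is a Dirac mass.} Given finitely many coefficients $c_\xi$, let $\kappa$ be the largest sum of $|c_\xi|$ over the $\xi$ in a plane through $0$. By the Cauchy--Schwarz inequality, the form $\kappa\sum|c_\xi||f_\xi|^2-|\sum c_\xi f_\xi|^2$ satisfies the hypothesis of Theorem \ref{tartar}. Applying that theorem to $f_{\xi,n}=e^{i\xi\cdot v_n}-z_\xi$, we get
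\begin{equation}\label{variance}
\Var_{\gamma_x}\Big(\sum c_\xi e^{i\xi\cdot w}\Big)\le\kappa\sum|c_\xi|\Var_{\gamma_x}\big(e^{i\xi\cdot w}\big).
\end{equation}
By approximation, for almost every $x$ this holds for all summable $(c_\xi)$.

Let $b:\RR^3\to[0,1]$ be smooth, equal to $1$ for $|y|\le2$ and to $0$ for $|y|\geq3$. Put $\Phi_0(y)=b(y)(1,y)\in\RR^4$. Then $|\Phi_0(y)-\Phi_0(y')|\geq c\min(1,|y-y'|)$ whenever $|y'|\le1$. Let $k$ be large, suppose that $\gamma_x(B(a,1/k))\geq1/2$, and put
\[
\Phi(w)=\Phi_0(k(w-a)),\qquad \mathcal I=\iint\min\big(1,k^2d(w,w')^2\big)\,d\gamma_x\,d\gamma_x .
\]
The triangle inequality through a third point of $B(a,1/k)$ gives $\mathcal I\le C\Var\Phi$. The Fourier coefficients of $\Phi$ are at most $Ck^{-3}(1+|\xi|/k)^{-6}$, so $\kappa\le C/k$. Also $\Var(e^{i\xi\cdot w})\le C(1+|\xi|/k)^2\mathcal I$. Thus \eqref{variance} gives $\mathcal I\le C\mathcal I/k$, and $\mathcal I=0$ if $k$ is large. We fix such a $k$ and put $\delta_2=1/k$.

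\emph{Step 2: $\gamma_x$ is a Dirac mass almost everywhere.} Let $Z$ be the set where it is a Dirac mass. For any basis of $\ZZ^3$, we have $x\in Z$ if and only if $|z_\xi(x)|=1$ for the three basis vectors $\xi$. Let $x_0$ be a density point of $Z$, let $x_1\neq x_0$, and let $t$ be small. Every open cone contains a basis of $\ZZ^3$. So we can choose a basis such that a translation along each of its vectors takes $B(x_1,t)$ into $B(x_0,2t)$. Since $z_\xi$ is constant along $\xi$,
\[
|B(x_1,t)\setminus Z|\le3\,|B(x_0,2t)\setminus Z|=o(t^3).
\]
Hence $Z$ has full measure. It follows that $v_n$ converges in measure to a map $v$, and that $\phi_\xi=\xi\cdot v \bmod 2\pi$ is constant along $\xi$.

\emph{Step 3: $v$ is affine.} Let $\Delta_h$ denote the difference operator with step $h$. Let $e$ be a coordinate vector, and let $\xi$ not be parallel to $e$. Since $\phi_\xi=\phi_{\xi+e}-\phi_e$, for small $s,t$ we have
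\[
\Delta_{se}\Delta_{te}\phi_\xi=\Delta_{se}\Delta_{t(\xi+e)}\phi_\xi=0 .
\]
Such vectors $\xi$ generate $\ZZ^3$, so $\Delta_{se}\Delta_{te}v=0$. Being measurable, $v$ is then affine on almost every line parallel to a coordinate axis. Its slopes along these lines are $\RR^3$-valued functions that satisfy the same difference equations. They are therefore affine in each variable separately, and hence locally polynomial. So $v$ is locally Lipschitz, and $\xi^\top(\nabla v)\xi=0$ for all $\xi\in\ZZ^3$. The symmetric part of $\nabla v$ vanishes, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmR}]
We derive a contradiction from \eqref{assume}. By the Hardy--Littlewood maximal inequality, there is a point $x_0\in\frac12B_*$ such that, uniformly for $0<s\le s_*/4$,
\begin{equation}\label{center}
\nu(B(x_0,s))=o(s^3/\ell),\qquad |B(x_0,s)\setminus U|=o(s^3).
\end{equation}
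Put $r_*=s_*/40$, and let $e_1,e_2,e_3$ be the coordinate vectors. For $1\le r\le r_*$ and $x\in B(0,5)$, define
\[
w_j(x)=u(x_0+rx+re_j)-u(x_0+rx),\qquad
\osc(r)=\max_j\ \min_{a\in\TT}\int_{B(0,1)}d(w_j,a)\,dx .
\]
The function $\osc$ is continuous. Since $A\to I$ uniformly, \eqref{center} and the Poincar\'e inequality give $\osc(1)\to0$. Fix a small $\delta_1\le\delta_2/4$, depending only on $K$. Let $r$ be the first radius at which $\osc(r)=\delta_1$, or $r_*$ if there is none. Passing to a subsequence, we may assume that $r/\ell\to\rho$, that $x_0/\ell$ converges, and that each $w_j$ generates a Young measure.

Fix a character $\xi$. Put $\phi(y)=\xi\cdot u(y)$ and $\phi_j(y)=\phi(y+re_j)$. Where $y$ and $y+re_j$ both lie in $U$, put
\[
Y=e^{i(\phi_j-\phi)}(\nabla\phi_j+\nabla\phi),
\]
and put $Y=0$ elsewhere. The key identity is
\[
(\nabla\phi_j-\nabla\phi)\cdot(\nabla\phi_j+\nabla\phi)=|\nabla\phi_j|^2-|\nabla\phi|^2 .
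\]
Since $|\nabla\phi|^2=\xi^\top AA^\top\xi$, it shows that
\[
\dv Y=i|\xi|^2\big(\lambda(y+re_j)^2-\lambda(y)^2\big)e^{i(\phi_j-\phi)}\one_U(y)\one_U(y+re_j),
\]
up to a measure bounded by $C_\xi$ times the sum of $\nu$ and its translate.

Now put $y=x_0+rx$. By \eqref{center}, the rescaled error measure has mass $o(1)$ on $B(0,5)$, and $Y-2\xi e^{i\xi\cdot w_j}\to0$ in $L^2$. By \eqref{metric},
\[
r\big(\lambda(y+re_j)^2-\lambda(y)^2\big)\to2(\kappa x_j+b_j)
\]
uniformly, where $\kappa=\mp\rho^3/2$, and the constants $b_j$ vanish if $\rho=0$. The field
\[
P_j(x)=\kappa\big(x_jx-\tfrac12|x|^2e_j\big)+b_jx
\]
satisfies $\xi\cdot\nabla(\xi\cdot P_j)=|\xi|^2(\kappa x_j+b_j)$. By Lemma \ref{murat}, the maps $w_j-P_j$ therefore satisfy hypothesis (1) of Lemma \ref{torus}. They satisfy hypothesis (2) because $\osc(r)\le\delta_1$. Hence, in measure on $B(0,5)$,
\[
w_j\to P_j(x)+a_j+S_jx,\qquad S_j^\top=-S_j .
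\]

Translations commute, so $\Delta_{e_k}w_j=\Delta_{e_j}w_k$. For $j\neq k$, the limit of this identity says that $2\kappa(x_je_k-x_ke_j)$ is constant in $\TT$. Thus $\kappa=0$, and so $\rho=0$. This implies that $P_j=0$, that $r<r_*$, and hence that $\osc(r)=\delta_1$. The identity now becomes
\[
S_je_k-S_ke_j\in3^{-K}\ZZ^3 .
\]
For any matrix $S$ and any $a\in\TT$, we have $\int_{B(0,1)}d(Sx,a)\,dx\geq c\min(1,\|S\|)$. Therefore $\|S_j\|\le C\delta_1$, and $S_je_k=S_ke_j$ if $\delta_1$ is small. The tensor $e_i\cdot S_je_k$ is symmetric in $j,k$ and skew in $i,k$, so it vanishes. Each $w_j$ then converges to a constant, which contradicts $\osc(r)=\delta_1$.
\end{proof}

\section{Asymptotics of the optimal density}\label{secasym}

\begin{proof}[Proof of Theorems \ref{thmS} and \ref{thmH}]
Put $R=\sqrt2/\theta$ and $\ell=R^{2/3}$. A uniformly random isometry turns a packing of the sphere into an invariant packing with the same density. In both geometries, an invariant packing with deficit $\mathfrak d$ has density
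\[
\frac{\pi}{\sqrt{18}}\,(1-\mathfrak d)\big(1+O(R^{-2})\big).
\]

Let $0<\eps<1/40$. By Theorem \ref{thmR}, for large $R$ every invariant packing has $\overline m\geq c\,\ell^{-1-\eps}$. The error term in Proposition \ref{stability} equals $\ell^{-1-1/40}$, which is of smaller order. Hence $\mathfrak d\geq c\,\ell^{-1-\eps}$. Since $\eps$ is arbitrary, this proves the left inequality in \eqref{main} for $\Delta_+$ and $\Delta_-$.

For the right inequality we use a patchwork of lattice packings, in the spirit of \cite{HW}. Let $Y$ be the sphere, or a fixed closed hyperbolic 3-manifold, scaled to curvature $\pm R^{-2}$. Take a maximal $\ell$-separated subset of $Y$. Each of its Voronoi cells contains the ball of radius $\ell/2$ about its center and is contained in the ball of radius $\ell$. In the projective chart at the center, the cell is a convex polytope, and the chart is $(1+C\ell^2/R^2)$-bi-Lipschitz on it. Place the lattice $(1+C\ell^2/R^2)\Lambda$ in this chart, and keep the points of the cell at distance at least $1$ from its boundary. Together these points form a packing of $Y$.

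The lattice cells of the points kept cover the polytope shrunk by the factor $1-C/\ell$. So the number of points is at least
\[
\tfrac12\operatorname{Vol}(Y)\Big(1-\frac C\ell-\frac{C\ell^2}{R^2}\Big)\ \geq\ \tfrac12\operatorname{Vol}(Y)\big(1-CR^{-2/3}\big).
\]
In the hyperbolic case, lift this packing to $X$ and place it by a uniformly random orthonormal frame of $Y$. The result is an invariant packing with the same density. This proves \eqref{main} in both cases.

Finally, $\tfrac12\operatorname{Vol}(S^3_R)=\pi^2R^3=2\sqrt2\,\pi^2\theta^{-3}$, which gives the formula for $N(\theta)$. The formula for $\theta_N$ follows by inversion, since $N(\theta)\geq N$ exactly when $\theta\le\theta_N$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BJ} J.~M.~Ball and R.~D.~James, \emph{Fine phase mixtures as minimizers of energy}, Arch. Rational Mech. Anal. 100 (1987), 13--52.

\bibitem{Bo} K.~B\"or\"oczky, \emph{Packing of spheres in spaces of constant curvature}, Acta Math. Acad. Sci. Hungar. 32 (1978), 243--261.

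\bibitem{BRR} K.~J.~B\"or\"oczky, D.~Radchenko and J.~P.~G.~Ramos, \emph{A quantitative stability result for the sphere packing problem in dimensions 8 and 24}, arXiv:2303.07908.

\bibitem{BR} L.~Bowen and C.~Radin, \emph{Densest packing of equal spheres in hyperbolic space}, Discrete Comput. Geom. 29 (2003), 23--39.

\bibitem{DM} G.~Dolzmann and S.~M\"uller, \emph{Microstructures with finite surface energy: the two-well problem}, Arch. Rational Mech. Anal. 132 (1995), 101--141.

\bibitem{FT} L.~Fejes T\'oth, \emph{Lagerungen in der Ebene, auf der Kugel und im Raum}, second edition, Springer, 1972.

\bibitem{FKS} M.~Friedrich, L.~Kreutz and B.~Schmidt, \emph{Emergence of rigid polycrystals from atomistic systems with Heitmann--Radin sticky disk energy}, Arch. Ration. Mech. Anal. 240 (2021), 627--698.

\bibitem{FJM} G.~Friesecke, R.~D.~James and S.~M\"uller, \emph{A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity}, Comm. Pure Appl. Math. 55 (2002), 1461--1506.

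\bibitem{HW} W.~Habicht and B.~L.~van der Waerden, \emph{Lagerung von Punkten auf der Kugel}, Math. Ann. 123 (1951), 223--234.

\bibitem{H1} T.~C.~Hales, \emph{A proof of the Kepler conjecture}, Ann. of Math. 162 (2005), 1065--1185.

\bibitem{H2} T.~C.~Hales, \emph{Dense sphere packings: a blueprint for formal proofs}, Cambridge University Press, 2012.

\bibitem{HF} T.~C.~Hales and S.~P.~Ferguson, \emph{A formulation of the Kepler conjecture}, Discrete Comput. Geom. 36 (2006), 21--69.

\bibitem{H+} T.~C.~Hales, J.~Harrison, S.~McLaughlin, T.~Nipkow, S.~Obua and R.~Zumkeller, \emph{A revision of the proof of the Kepler conjecture}, Discrete Comput. Geom. 44 (2010), 1--34.

\bibitem{HZ} J.~Hamkins and K.~Zeger, \emph{Asymptotically dense spherical codes, I and II}, IEEE Trans. Inform. Theory 43 (1997), 1774--1798.

\bibitem{L} J.~C.~Lagarias, \emph{Bounds for local density of sphere packings and the Kepler conjecture}, Discrete Comput. Geom. 27 (2002), 165--193.

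\bibitem{Ma} A.~L.~Mackay, \emph{The packing of three-dimensional spheres on the surface of a four-dimensional hypersphere}, J. Phys. A 13 (1980), 3373--3379.

\bibitem{Mu} F.~Murat, \emph{L'injection du c\^one positif de $H^{-1}$ dans $W^{-1,q}$ est compacte pour tout $q<2$}, J. Math. Pures Appl. 60 (1981), 309--322.

\bibitem{P} A.~V.~Pogorelov, \emph{Extrinsic geometry of convex surfaces}, Amer. Math. Soc., 1973.

\bibitem{SM} J.-F.~Sadoc and R.~Mosseri, \emph{Geometrical frustration}, Cambridge University Press, 1999.

\bibitem{S} S.~\'Swierczkowski, \emph{On chains of regular tetrahedra}, Colloq. Math. 7 (1959), 9--10.

\bibitem{T} L.~Tartar, \emph{Compensated compactness and applications to partial differential equations}, in: Nonlinear analysis and mechanics: Heriot--Watt Symposium, Vol. IV, Pitman, 1979, 136--212.

\end{thebibliography}
\end{document}
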